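# Four closed geodesics on bumpy Finsler manifolds with finite fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every bumpy Finsler metric on a closed manifold of dimension at least three with finite fundamental group has at least four prime closed geodesics. No assumption on curvature or Morse indices is made. The bound is sharp on $S^3$ and $S^4$, and proves Anosov's conjecture for all bumpy metrics on these spheres. The main step shows that, if there are finitely many prime closed geodesics, then the Morse type numbers exceed the equivariant Betti numbers of the loop space by the same constant in all large degrees.

## 1. Introduction

Closed geodesics are counted as oriented curves, up to a shift of parameter. A Finsler metric is *bumpy* if all its closed geodesics, including iterates, are nondegenerate. Manifolds are connected.

Katok [Ka, Zi] constructed bumpy metrics on $S^n$ with exactly $2\lfloor (n+1)/2\rfloor$ prime closed geodesics. Anosov [An] conjectured that no Finsler metric on $S^n$ has fewer. Bangert and Long [BL] proved this for $n=2$.

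### Previous results

For $n\ge3$, the best bound I know of for arbitrary bumpy metrics is **two**. It is due to Duan–Long [DL2] and Rademacher [Ra3] for spheres, and to Duan–Long–Wang [DLW1] for simply connected manifolds. On bumpy rational homology $3$-spheres, Duan and Long [DL1] proved that there are either exactly two prime closed geodesics, both non-hyperbolic, or at least three.

Larger bounds have required extra hypotheses.

* Suppose that no closed geodesic has Morse index zero. On bumpy $S^3$, Duan–Liu [DLiu] then obtained three prime closed geodesics, and Duan–Qi [DQ] obtained four.
* Under the same hypothesis, Duan and Xie obtained $(n+5)/2$ on bumpy $S^n$ for odd $n$ (see the account in [LQ]). Liu–Qi [LQ] extended this to space forms in October 2026.
* Anosov's bound is known for bumpy metrics under curvature pinching [Wa], or when closed geodesics of certain low indices are excluded [DLW2, GGM].

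### New results

**Theorem A.** *Let $M$ be a closed manifold of dimension $n\ge3$ with finite fundamental group. Every bumpy Finsler metric on $M$ has at least four prime closed geodesics.*

By Katok's examples this is sharp for $S^3$ and $S^4$. In particular, the first alternative in the theorem of [DL1] never occurs, and "three" in the second becomes the optimal "four".

Every Finsler metric on a closed $3$-manifold with infinite fundamental group has infinitely many prime closed geodesics [RT]. Hence **every bumpy Finsler metric on every closed $3$-manifold has at least four.**

Theorem A follows from a structure theorem. The numbers $M_d$, $b_d$ and $r\ge4$ in it are defined in Section 2. For simply connected $M$, the $M_d$ are the usual Morse type numbers, and the $b_d$ are the rational $S^1$-equivariant Betti numbers of the free loop space relative to the constant loops. For spheres and spherical space forms, $r=2\lfloor (n+1)/2\rfloor$.

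**Theorem B.** *Let $M$ be as in Theorem A, with a bumpy Finsler metric having exactly $q<\infty$ prime closed geodesics. There is an integer $J\ge0$ such that*
$$M_d=b_d+J\qquad\text{for all } d\ge n. \tag{1.1}$$
*Moreover,*
$$q\ \ge\ \max\{r-J,\,2\}+\min\{J,\,2\}. \tag{1.2}$$

The right side of (1.2) equals $r$ if $J\le2$, and is at least $4$ if $J\ge2$. So Theorem B implies Theorem A.

**Corollary C.** *In the situation of Theorem B:*

1. *If $M=S^n$ and at most one prime closed geodesic has index congruent to $n$ modulo $2$, then $q\ge2\lfloor (n+1)/2\rfloor$.*
2. *If $n\ge5$ is odd and no contractible closed geodesic has index zero, then $q\ge(n+7)/2$. For $S^5$ this is Anosov's bound.*
3. *If $n$ is even, at least two prime closed geodesics are non-hyperbolic.*

Part 2 improves the bounds of Duan–Xie and Liu–Qi. In part 3, one non-hyperbolic geodesic was known on spheres from [Ra1]. We do not settle Anosov's conjecture for degenerate metrics, or for all bumpy metrics when $n\ge5$.

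### Method and credit

We study the barcode of the loop space over $\mathbb F_p$ for large primes $p$. Let $f(t)$ count the finite bars at level $t$ whose degree has the parity of $n-1$. We show that $f$ is bounded and that $f(pt)\ge f(t)$. So $f$ is constant on long intervals. On those intervals certain equivariant cohomology modules are free over $\mathbb F_p[u]$, and this forces (1.1).

The idea of combining boundedness with the Smith inequality comes from Çineli–Ginzburg–Gürel [CGG]. An argument of this kind with $p=2$ and reversal of loops underlies the recent work on infinitely many Riemannian closed geodesics by Chen–Deng–Zhang [CDZ], who credit the strategy to a September 2026 preprint of OpenAI. Reversal is not available for Finsler metrics.

The uniform bound on bars in Section 3, and its proof by a square of cuts, appear in [CDZ] for Riemannian metrics and $\mathbb F_2$ coefficients; see also [GH, HR]. We give a full proof because we need Finsler metrics, odd primes, and a constant independent of $p$. Lemma 5.1 is a form of the common index jump theorem [LZ, DLW2]. The new steps are the one-parity Smith inequality, the exact counts obtained from its equality case, and their combination with Lemma 5.2.

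## 2. Preliminaries

From now on $(M,F)$ is as in Theorem B, with prime closed geodesics $a_1,\dots,a_q$. Let $X$ be the universal cover, $\Gamma$ the deck group, and $\chi:\Gamma\to\{\pm1\}$ the orientation character. For $M=S^n$ the reader may ignore $\Gamma$ and $\chi$.

Let $\Lambda=H^1(S^1,X)$, with its rotation action, and put
$$\mathcal L(\gamma)=\Big(\int_0^1F(\dot\gamma)^2\Big)^{1/2},\qquad \Lambda^t=\{\mathcal L<t\}.$$
Let $c_j=a_j^{o_j}$ be the first contractible iterate of $a_j$, and $L_j$ its length. Note that $o_j$ divides $|\Gamma|$. The nonconstant critical points in $\Lambda$ are the lifts of the $c_j^m$, with critical values $mL_j$.

A degree $d$ is called **principal** if $d\equiv n-1\pmod 2$.

### 2.1. Indices

We use the nondegenerate case of the Bott–Long iteration formula ([Bo]; [Lo, Theorem 8.3.1]). For each $c=c_j$ there are an integer $h$ and irrational numbers $\alpha_1,\dots,\alpha_\mu$, with $0\le\mu\le n-1$, such that
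$$i(c^m)=mh+\sum_{i=1}^{\mu}\big(2\lfloor m\alpha_i\rfloor+1\big)=m\Delta+G(m\alpha). \tag{2.1}$$
Here $\Delta=h+2\sum\alpha_i$ is the mean index, and $G(x)=\sum(1-2\{x_i\})$ on $(\mathbb R/\mathbb Z)^\mu$. Thus
$$|i(c^m)-m\Delta|\le n-1. \tag{2.2}$$
For hyperbolic $c$ we have $\mu=0$. Bott's formula also shows that the parity of $i(a_j^m)$ depends only on the parity of $m$, and that mean index zero forces all iterates to have index zero.

Every $\Delta_j$ is positive. Otherwise there would be infinitely many critical circles of index $0$ and only finitely many of index $1$, contradicting the connectedness of $\Lambda$. We call $\rho_j=\Delta_j/L_j$ the **slope** of $c_j$ and of its iterates.

### 2.2. Topology of the loop space

By (2.2), the number of critical circles of index $d$ is bounded in $d$. Hence so are the Betti numbers of $\Lambda$. By the theorem of Vigué-Poirrier and Sullivan [VS], this forces
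$$H^*(X;\mathbb Q)=\mathbb Q[x]/(x^{\nu+1}),\qquad \deg x=\kappa,\quad n=\kappa\nu,$$
where $\nu=1$ if $\kappa$ is odd. Define the even number
$$D=n+\kappa-2\quad(\kappa\text{ even}),\qquad D=n-1\quad(\kappa\text{ odd}).$$

The Sullivan model of $\Lambda$ [VS] gives a basis $\omega_{ik},\xi_{ik}$ of $\widetilde H^*(\Lambda;\mathbb Q)$, where $1\le i\le\nu$ and $k\ge0$.

* For odd $\kappa$, $\omega_{1k}=\bar x^{k+1}$ and $\xi_{1k}=x\bar x^k$.
* For even $\kappa$, with $dy=x^{\nu+1}$, we have $\omega_{ik}=x^{i-1}\bar x\bar y^k$ and $\xi_{ik}=x^i\bar y^k+k(\nu+1)\,y\,\omega_{i,k-1}$.

The class $\omega_{ik}$ has the principal degree $i\kappa-1+kD$, and $\xi_{ik}$ has degree one higher. The operator $S$ induced by rotation is the derivation $x\mapsto\bar x$, $y\mapsto\bar y$. It kills $\omega_{ik}$ and sends $\xi_{ik}$ to a nonzero multiple of $\omega_{ik}$.

Equivariant cohomology means Borel cohomology, and $u$ is the generator of $H^2(BS^1)$. A prime $p$ is called *large* if it lies outside a fixed finite set depending on $M$. In particular, we require $p\nmid 2(\nu+1)|\Gamma|$ and $H^*(X;\mathbb F_p)=\mathbb F_p[x]/(x^{\nu+1})$.

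**Lemma 2.1.** *For large $p$, the Betti numbers of $\Lambda$ over $\mathbb F_p$ and $\mathbb Q$ agree, and $H^d_{S^1}(\Lambda;\mathbb F_p)\to H^d(\Lambda;\mathbb F_p)$ is onto for principal $d$.*

*Proof.* The Eilenberg–Moore spectral sequence for $\Lambda$ starts from the Hochschild homology of $H^*(X;\mathbb F_p)$ (see [Mc, Sm]). For a truncated polynomial algebra with $p\nmid 2(\nu+1)$, this has exactly the dimensions of the rational basis above, together with the unit. So the mod $p$ Betti numbers are at most the rational ones. They are therefore equal, and $H^*(\Lambda;\mathbb Z_{(p)})$ is torsion-free.

Consider the Serre spectral sequence of the Borel construction over $\mathbb Z_{(p)}$. Its bottom row splits off, because the action has a fixed point. We have $d_2=uS$ up to sign. By torsion-freeness, $d_2$ vanishes on principal rows and is injective on the other rows of positive degree. Off the bottom row, $E_3$ is thus concentrated in one parity, and the sequence collapses. Every principal class therefore extends equivariantly. Now reduce modulo $p$. ∎

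Over $\mathbb Q$, the same spectral sequence identifies the equivariant cohomology of $\Lambda$ relative to a constant loop with the span of the $\omega_{ik}$.

For $\Gamma$-invariant subsets of $\Lambda$, we write $\mathsf H$ for **the summand of homology or cohomology on which $\Gamma$ acts through $\chi$**. Over $\mathbb Q$, and over $\mathbb F_p$ for large $p$, taking this summand is exact.

A nontrivial deck transformation sends $x$ to $\pm x$ and has Lefschetz number zero. So there are two cases.

* $M$ is orientable and $\Gamma$ fixes $x$. Put $I=\{1,\dots,\nu\}$.
* $M$ is non-orientable, $\kappa$ is even, $\nu$ is odd, and $\Gamma=\mathbb Z/2$ acts by $x\mapsto-x$, $y\mapsto y$. Put $I=\{1,3,\dots,\nu\}$.

In both cases $\omega_{ik}$ and $\xi_{ik}$ belong to $\mathsf H^*$ exactly when $i\in I$. Let $\varepsilon_d=1$ if $d=i\kappa-1+kD$ for some $i\in I$ and $k\ge0$, and let $\varepsilon_d=0$ otherwise. Over $\mathbb Q$ and over $\mathbb F_p$ for large $p$,
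$$\dim\mathsf H_d(\Lambda)=\varepsilon_d+\varepsilon_{d-1}\qquad(d\ge1). \tag{2.3}$$

Put $b_d=\dim\mathsf H^d_{S^1}(\Lambda,X;\mathbb Q)$. The exact sequence of the pair gives $b_d=0$ for non-principal $d$, and
$$b_d=\varepsilon_d+\#\{i\in I: i\kappa<d\}\qquad(d\text{ principal}). \tag{2.4}$$
For simply connected $M$ these are the numbers in [Ra1]. Define
$$r=n+1\quad(n\text{ odd}),\qquad r=\sum_{i\in I}i\kappa\quad(n\text{ even}).$$
Since $\nu\in I$ and $n\ge3$, we have $r\ge4$.

Let $d_0\ge n$, and let $T$ be a sufficiently large multiple of $D$. Then $\varepsilon_{T\pm d}=\varepsilon_d$ for $1\le d\le d_0$. Also $\varepsilon_0=0$, while $\varepsilon_T$ is $1$ for odd $n$ and $0$ for even $n$. There are $i\kappa$ principal integers $d$ with $|d|<i\kappa$. Hence (2.4) gives
$$\sum_{|d|\le d_0}b_{T+d}=2\sum_{d=0}^{d_0}b_d+r. \tag{2.5}$$

### 2.3. Morse theory

We use the standard Morse theory of nondegenerate closed Finsler geodesics [Ra2, §6]. The local homology of a critical circle is that of its negative disc bundle modulo the boundary. For $c_j^m$, the orientation monodromy of this bundle is $(-1)^{i(c_j^m)-i(a_j)}$. Passing to $\mathsf H$ twists it by $\chi(a_j)$. Call $c_j^m$ **good** if
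$$(-1)^{i(c_j^m)-i(a_j)}=\chi(a_j).$$
For each $j$, goodness depends only on the parity of $m$, and all good iterates have indices of the same parity.

Over $\mathbb Q$, or over $\mathbb F_p$ for large $p$, the contribution of $c_j^m$ is as follows.

* Its local $\mathsf H_*$ has dimension one in each of the degrees $i(c_j^m)$ and $i(c_j^m)+1$ if it is good. It vanishes in all other cases.
* Suppose the characteristic does not divide $m$. Then its local $\mathsf H^*_{S^1}$ is one-dimensional, in degree $i(c_j^m)$, if it is good, and is zero otherwise.

Let $M_d^j$ be the number of good iterates of $c_j$ of index $d$, and put $M_d=\sum_jM_d^j$. These numbers are bounded, and vanish for $d<0$. The rational equivariant Morse relations are
$$M_d=b_d+Q_d+Q_{d-1},\qquad Q_d\ge0,\quad Q_{-1}=0. \tag{2.6}$$

The groups $H_*(\Lambda^t;\mathbb F_p)$, $t>0$, form a persistence module and so decompose into *bars*. The barcode of $\mathsf H_*(\Lambda^t;\mathbb F_p)$ is part of this barcode. At a critical value, the dimension of the local homology in degree $d$ is the number of degree $d$ bars beginning there plus the number of degree $d-1$ bars ending there.

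## 3. A uniform bound on bars

**Proposition 3.1.** *There is a constant $C$, independent of the large prime $p$, such that in the barcode of $H_*(\Lambda^t;\mathbb F_p)$:*

* *(a) every finite bar has length at most $C$;*
* *(b) infinite bars of degrees $d$ and $d'$ begin within $C(1+|d-d'|)$ of each other.*

In this section the coefficients are $\mathbb F_p$, and all constants depend only on $(M,F)$.

### 3.1. Length and based loops

For based or free loops, we may replace $\mathcal L$ by the length $\ell\le\mathcal L$. Indeed, a compact family in $\{\ell<t\}$ deforms into broken geodesics with $N$ segments, without increasing $\ell$ or $\mathcal L$. Let $\ell_i$ be the lengths of the segments. Change their durations linearly to $(\ell_i+\epsilon)/(\ell+N\epsilon)$. The function $\mathcal L^2$ is convex in the durations, and its final value is at most $\ell(\ell+N\epsilon)$, which is less than $t^2$ for small $\epsilon$. So $\{\mathcal L<t\}\subset\{\ell<t\}$ is a weak equivalence. For the rest of this section, superscripts denote open length sublevels.

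Let $P_{xy}$ be the space of $H^1$ paths in $X$ from $x$ to $y$, and let $\Omega$ be a based loop space. Concatenation with fixed paths gives homotopy equivalences between these spaces. The maps and homotopies increase length by bounded amounts.

The Pontryagin algebra $H_*(\Omega)$ has dimension at most one in each degree. It is spanned by the nonzero classes
$$\Theta^k,\quad \sigma\Theta^k\qquad(k\ge0),\qquad \deg\Theta=D,\quad\deg\sigma=D+1-n,$$
where $\sigma=1$ if $\kappa$ is odd. This is the standard computation by the multiplicative Eilenberg–Moore spectral sequence $\operatorname{Ext}_{H^*(X)}(\mathbb F_p,\mathbb F_p)\Rightarrow H_*(\Omega)$. It collapses because its initial term already has the rational Betti numbers of $\Omega$.

For all large $p$, the class $\Theta$, and $\sigma$ when $\sigma\ne1$, can be represented by fixed maps of spheres that generate $\pi_*(\Omega)\otimes\mathbb Q$. These classes are primitive. Hence cap product with the class dual to $\sigma$ sends $\sigma\Theta^k$ to $\pm\Theta^k$.

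The *level* of a class is the infimum of the $t$ for which it comes from $\Omega^t$. Let $\lambda_k$ be the level of $\Theta^k$. Concatenation adds lengths, and cap products do not raise levels. So there is a constant $C_0$ with
$$\lambda_0=0,\qquad\lambda_{k+1}\le\lambda_k+C_0,\qquad \lambda_k\le\operatorname{level}(\sigma\Theta^k)\le\lambda_k+C_0. \tag{3.1}$$
The $\lambda_k$ are unbounded, because each sublevel has a finite-dimensional model. Put
$$\tau_d=\max\{\lambda_k:kD\le d\},$$
and $\tau_d=0$ for $d<0$. Then $0\le\tau_{d+1}-\tau_d\le C_0$.

### 3.2. The square of cuts

**Lemma 3.2.** *There is a constant $C$ such that a class $z\in H_d(\Omega^t)$ vanishes in $\Omega^{t+C}$ if either $z$ vanishes in $\Omega$ or $t<\tau_d-C$.*

*Proof.* Fix four distinct points $x_0,x_1,y_0,y_1$ of $X$. It suffices to prove the statement for $z\in H_d(P^t_{x_0x_1})$. Enlarge $C_0$ so that it bounds the length added by the equivalences between $\Omega$ and the path spaces with these endpoints.

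Let $k\ge1$ be least with $\lambda_k>t+2+C_0$, and put $g=\deg(\sigma\Theta^k)$. By (3.1) there are a constant $C_1$ and classes
$$\eta\in H^g(P_{y_0x_1},P^{t+2}_{y_0x_1}),\qquad w\in H_{g+n-1}(P_{y_0y_1}^{t+C_1})$$
with the following properties. The image $\bar\eta\in H^g(P_{y_0x_1})$ of $\eta$ is nonzero, and $w$ represents $\Theta^{k+1}$.

If $\tau_d>t+2+2C_0$, then $\tau_d>\max\{\lambda_0,\dots,\lambda_k\}$, so $d\ge(k+1)D>g$. We may therefore assume:
$$z\text{ vanishes in }P_{x_0x_1},\quad\text{or}\quad d>g. \tag{3.2}$$

Choose a tubular neighbourhood $U$ of the diagonal of $X\times X$ that contains no pair of distinct points among the four chosen. Take it so small that the two points of each pair in $U$ are joined, in both directions, by continuously varying paths of length less than $1$. Set
$$Y=P^t_{x_0x_1}\times P_{y_0y_1}^{t+C_1}\times[0,1]^2,\qquad Y_0=\{(\gamma,\gamma',s,s')\in Y:(\gamma(s),\gamma'(s'))\in U\}.$$
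Excision and cap product with the pulled-back Thom class of the diagonal give a map $H_*(Y)\to H_{*-n}(Y_0)$. Apply it to $z\times w\times[\partial[0,1]^2]=0$. The corners of the square lie outside $Y_0$. So the four sides give four classes in $H_{d+g}(Y_0)$, each supported over its own side, and their sum is zero.

On $Y_0$, exchange the tails of the two paths:
$$\alpha=\gamma|_{[0,s]}*(\text{short path})*\gamma'|_{[s',1]},\qquad \beta=\gamma'|_{[0,s']}*(\text{short path})*\gamma|_{[s,1]}.$$
Each piece is given one third of the parameter interval. This defines continuous maps $\alpha:Y_0\to P_{x_0y_1}$ and $\beta:Y_0\to P_{y_0x_1}$ with
$$\ell(\alpha)+\ell(\beta)<2t+C_1+2.$$
On $Y_1=\{\ell(\beta)>t+1\}$ we have $\ell(\alpha)<t':=t+C_1+1$. The open sets $Y_1$ and $\{\ell(\beta)<t+2\}$ cover $Y_0$. Excision and cap product with $\beta^*\eta$, followed by $\alpha_*$, therefore define
$$\Psi:H_{d+g}(Y_0)\longrightarrow H_d(Y_1)\longrightarrow H_d(P^{t'}_{x_0y_1}).$$
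On any subspace of $Y_0$ where $\ell(\alpha)<t'$, naturality gives $\Psi=\alpha_*(\beta^*\bar\eta\cap\,\cdot\,)$. We now evaluate $\Psi$ on the four classes.

*The side $s'=0$.* Here $\ell(\beta)<t+1$, so the side misses $Y_1$. It contributes zero.

*The side $s'=1$.* Here $\ell(\alpha)<t'$. Both $\alpha$ and the condition defining $Y_0$ depend only on $(\gamma,s)$. The class is a cross product $\zeta\times w$, and its contribution is $\pm\alpha_*((\beta^*\bar\eta/w)\cap\zeta)$. The slant product $\beta^*\bar\eta/w$ vanishes because $\deg w>g$.

*The side $s=0$.* Again $\ell(\alpha)<t'$. Now $\alpha$ and the condition defining $Y_0$ depend only on $(\gamma',s')$. The contribution has the form $\pm\alpha_*((\beta^*\bar\eta/z)\cap\zeta')$. The map $\beta$ extends to all $\gamma\in P_{x_0x_1}$, so the slant product vanishes in both cases of (3.2).

*The side $s=1$.* Here $\beta$ and the condition defining $Y_0$ depend only on $(\gamma',s')$. The class is $\pm z\times\zeta''$, with $\deg\zeta''=g$. We claim that $\beta_*\zeta''\ne0$.

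Let $\mathcal P\to X$ be the endpoint fibration on paths starting at $y_0$, and let $\mathcal P'$ be its restriction over $X\setminus\{x_1\}$. The paths $\gamma'|_{[0,s']}$ define a class in $H_{g+n}(\mathcal P,\mathcal P')$ whose boundary is, up to sign, the image of $w$. The Thom isomorphism $H_{g+n}(\mathcal P,\mathcal P')\cong H_g(P_{y_0x_1})$ sends this class to $\pm\beta_*\zeta''$. So it suffices to show that $w\ne0$ in $H_*(\mathcal P')$.

In the Serre spectral sequence of $\mathcal P'$, a differential hitting $w$ would start from
$$H_{i\kappa}(X\setminus\{x_1\})\otimes H_{(k+1)D+1-i\kappa}(\Omega),\qquad 0<i<\nu.$$
If such an $i$ exists, then $\kappa$ is even. The degree $(k+1)D+1-i\kappa$ is then odd. It is not congruent to $\kappa-1$ modulo $D$, because $0<(i+1)\kappa-2<D$. So the second factor vanishes, which proves the claim.

Since $H_g(P_{y_0x_1})$ is one-dimensional, $\langle\bar\eta,\beta_*\zeta''\rangle\ne0$. Hence $\beta^*\eta\cap\zeta''$ is a combination of points in $\{\ell(\beta)>t+1\}$ whose coefficients $e_i$ have nonzero sum. This side therefore contributes $\pm\sum e_i\,z*\delta_i$, where the $\delta_i$ are paths from $x_1$ to $y_1$ of length less than $C_1+1$.

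The four contributions sum to zero, so $\sum e_i\,z*\delta_i=0$ in $H_d(P^{t'}_{x_0y_1})$.

All paths from $x_1$ to $y_1$ of length less than $C_1+1$ can be joined to one fixed path $\delta$ through paths of uniformly bounded length. Indeed, they deform into a compact family of broken geodesics, and $X$ is simply connected. Since $\sum e_i\neq0$, the class $z*\delta$ vanishes at level $t$ plus a constant. The same then holds for $z$. ∎

### 3.3. Proof of Proposition 3.1

Call a filtered space $Z$ *controlled* if there is a constant $C$ such that, for all $d$ and $t>0$:

* (A) $H_d(Z^t)\to H_d(Z^{t+C})$ is zero when $t<\tau_d-C$;
* (B) $H_d(Z,Z^t)\to H_d(Z,Z^{t+C})$ is zero when $t>\tau_d+C$.

The space $\Omega$ is controlled. Property (A) is part of Lemma 3.2. For (B), the boundary of a relative class dies after a bounded shift, by Lemma 3.2. The shifted class then comes from $H_d(\Omega)$. It vanishes because $H_d(\Omega^t)\to H_d(\Omega)$ is onto for $t>\tau_d+C_0$.

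For open $O\subset X$, let $\Lambda_O=\{\gamma\in\Lambda:\gamma(0)\in O\}$. Cover $X$ by finitely many small balls $O_1,\dots,O_N$. If $O$ lies in one ball, conjugation by a continuous family of paths gives $\Lambda_O\simeq O\times\Omega$, with bounded changes of length. We have $H_i(O)=0$ for $i>n$, and $0\le\tau_{d+1}-\tau_d\le C_0$. So the Künneth formula shows that $\Lambda_O$ is controlled.

If $\Lambda_{O'}$, $\Lambda_{O''}$ and $\Lambda_{O'\cap O''}$ are controlled, then so is $\Lambda_{O'\cup O''}$. To see this, use the absolute or relative Mayer–Vietoris sequence. One bounded shift kills the boundary of a class. The shifted class comes from the two pieces, and a second bounded shift kills it.

By induction on $j$, the space $\Lambda_O$ is controlled for every open $O\subset O_1\cup\dots\cup O_j$. So $\Lambda$ is controlled, with a constant $C$ independent of $p$.

Consider a finite bar of degree $d$ with endpoints $a<b$ and length greater than $C$. By (A), $a\ge\tau_d-C$. By (B) in degree $d+1$, $b\le\max\{a,\tau_{d+1}+C\}+C$. So $b-a$ is uniformly bounded, which proves (a).

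By (A) and (B), an infinite bar of degree $d$ begins in $[\tau_d-C,\tau_d+2C]$. This proves (b). ∎

## 4. A Smith inequality and its equality case

Fix a large prime $p$. Use coefficients $\mathbb F_p$ and the sublevels of $\mathcal L$, and put $R=\mathbb F_p[u]$. Superscripts $\mathrm{pr}$ and $\mathrm{np}$ denote the sums over principal and non-principal degrees. For a regular value $t$, define
$$K_t=\operatorname{coker}\big(\mathsf H^{\rm pr}(\Lambda)\to\mathsf H^{\rm pr}(\Lambda^t)\big),\qquad N_t=\operatorname{coker}\big(\mathsf H_{S^1}^{\rm pr}(\Lambda)\to\mathsf H_{S^1}^{\rm pr}(\Lambda^t)\big).$$

From now on, bars are those of $\mathsf H_*(\Lambda^t)$. For principal $d$, the number of finite bars of degree $d$ containing $t$ is $\dim K_t^d$. Put $f(t)=\dim K_t$.

**The function $f$ is bounded.** Indeed, by Proposition 3.1 every finite bar containing $t$ ends in $[t,t+C]$. The number of iterates with length in this interval is bounded independently of $t$.

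**Lemma 4.1.** *For every regular value $t$,*
$$f(t)\ge\operatorname{rank}_RN_t\ge f(t/p).$$
*If $f(t)=f(t/p)$, then $N_t$ is free over $R$, the natural map $N_t/uN_t\to K_t$ is an isomorphism, and $u$ is injective on $\mathsf H^{\rm np}_{S^1}(\Lambda^t)$.*

*Proof.* Note that $t/p$ is also regular. The Gysin sequence gives
$$0\to\mathsf H^{\rm pr}_{S^1}(\Lambda^t)/u\to\mathsf H^{\rm pr}(\Lambda^t)\to\ker\big(u\,|\,\mathsf H^{\rm np}_{S^1}(\Lambda^t)\big)\to0.$$
By Lemma 2.1, $\mathsf H^{\rm pr}_{S^1}(\Lambda)$ and $\mathsf H^{\rm pr}(\Lambda)$ have the same image in the middle term. Dividing by that image gives
$$0\to N_t/uN_t\to K_t\to\ker\big(u\,|\,\mathsf H^{\rm np}_{S^1}(\Lambda^t)\big)\to0. \tag{4.1}$$
So the graded module $N_t$ is finitely generated, and
$$f(t)\ge\dim N_t/uN_t\ge\operatorname{rank}N_t.$$
The second inequality is an equality exactly when $N_t$ is free.

Let $Z\subset\Lambda$ be the fixed set of $\mathbb Z/p\subset S^1$, and let $Z^t=Z\cap\Lambda^t$. The $p$-fold iteration map identifies $(\Lambda,\Lambda^{t/p})$ with $(Z,Z^t)$, compatibly with $\Gamma$.

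Let $v$ generate $H^1(B\mathbb Z/p)$. For any $S^1$-space $Y$, apply Leray–Hirsch to the circle bundle between its two Borel constructions. This gives, naturally in $Y$,
$$H^*_{\mathbb Z/p}(Y)=H^*_{S^1}(Y)\oplus vH^*_{S^1}(Y),\qquad v^2=0. \tag{4.2}$$
Since $\mathbb Z/p$ acts trivially on $Z$, dividing by $v$ gives compatible graded isomorphisms
$$H^*_{S^1}(Z)\cong H^*(\Lambda)\otimes R,\qquad H^*_{S^1}(Z^t)\cong H^*(\Lambda^{t/p})\otimes R.$$
Restriction to the fixed set therefore induces an $R$-linear map $N_t\to K_{t/p}\otimes R$.

The space $\Lambda^t$ is $\mathbb Z/p$-homotopy equivalent to a finite-dimensional manifold of broken geodesics, with the number of vertices divisible by $p$. By the localization theorem [Br, Ch. VII], the restriction $H^*_{\mathbb Z/p}(\Lambda^t)\to H^*_{\mathbb Z/p}(Z^t)$ is an isomorphism after inverting $u$. By (4.2), the same holds for $S^1$.

Thus $N_t\to K_{t/p}\otimes R$ is onto after inverting $u$, and $\operatorname{rank}N_t\ge f(t/p)$. The assertions about equality follow from (4.1). ∎

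Put $\ell_0=(2\sum_j1/L_j)^{-1}$. By counting critical values, every sufficiently long interval contains a closed interval of length $\ell_0$ consisting of regular values.

**Proposition 4.2.** *There are intervals $W=[t_0,t_1]$ of length $p\ell_0$, with regular endpoints and with $t_0$ arbitrarily large, such that:*

1. *For regular $t\in W$, the module $N_t$ is free. The degrees of its generators are those of the finite bars of principal degree containing $t$.*
2. *For every principal $d$, the following three numbers are equal:*
   * *the number of good iterates of index $d+1$ with length in $W$;*
   * *the number of bars of degree $d$ ending in $W$;*
   * *$\dim N_{t_0}^d-\dim N_{t_1}^d$.*

*Proof.* The bounded integer-valued function $f$ attains its maximum $f_{\max}$ on some interval $(a,b)$. By Lemma 4.1, $f=f_{\max}$ at all regular values in $(p^ka,p^kb)$, for every $k\ge0$.

For large $k$, choose a closed interval $W'\subset(p^{k-1}a,p^{k-1}b)$ of length $\ell_0$ consisting of regular values. Put $W=pW'$, moving $W'$ slightly to make the endpoints of $W$ regular. For regular $t\in W$ we have $f(t)=f(t/p)=f_{\max}$. So the equality case of Lemma 4.1 applies, which proves part 1.

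If $mL_j\in W$, then $p\nmid m$, since otherwise $W'$ would contain a critical value. Take regular values $s<t$ in $W$ with exactly one critical value between them, and put $E=\mathsf H^*_{S^1}(\Lambda^t,\Lambda^s)$. By §2.3, $E$ is a direct sum of one-dimensional $R$-modules, one for each good iterate at this level. In particular, $uE=0$.

Let $d$ be principal. The map $E^{d+1}\to\mathsf H^{d+1}_{S^1}(\Lambda^t)$ is zero, because $u$ is injective on its target. The exact sequence of the pair therefore yields an exact sequence
$$N_t^d\longrightarrow N_s^d\longrightarrow E^{d+1}\longrightarrow0, \tag{4.3}$$
compatible with multiplication by $u$.

The modules $N_t$ and $N_s$ are free of the same rank, and the cokernel is finite-dimensional. So $N_t\to N_s$ is injective, and
$$\dim N_s^d-\dim N_t^d=\dim E^{d+1}.$$
Reducing (4.3) modulo $u$ gives
$$E^{d+1}\cong\operatorname{coker}(K_t^d\to K_s^d)=\operatorname{coker}\big(\mathsf H^d(\Lambda^t)\to\mathsf H^d(\Lambda^s)\big).$$
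The dimension of the last space is the number of degree $d$ bars ending between $s$ and $t$. Summing over the critical values in $W$ proves part 2. ∎

## 5. Two lemmas on indices

**Lemma 5.1.** *Fix $d_0\ge n$. There is an infinite set of positive multiples $T$ of $D$, with bounded gaps, having the following property. For each $j$ there is an even $k_j>0$ such that*
$$|k_j\Delta_j-T|<1,\qquad |i(c_j^{k_j})-T|\le n-1,$$
*and*
$$M^j_{T+d}=M_d^j+M^j_{-d}+z_d^j\qquad(|d|\le d_0). \tag{5.1}$$
*Here $z_d^j=1$ if $c_j^{k_j}$ is good and has index $T+d$, and $z_d^j=0$ otherwise.*

*Proof.* Define $i_j(l)$ by (2.1) for all integers $l\ne0$. Then $i_j(-l)=-i_j(l)$. Choose $l_0$ with $l_0\Delta_j>d_0+n$ for every $j$.

Consider the large multiples $T$ of $D$ for which all the numbers $T/(2\Delta_j)$ and $T\alpha_{j,i}/\Delta_j$ are within $\epsilon$ of integers. These are the return times of a torus translation to a neighbourhood of $0$, so they have bounded gaps.

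Let $k_j$ be the even integer nearest to $T/\Delta_j$. Then $k_j\Delta_j-T$ and the distances from $k_j\alpha_{j,i}$ to $\mathbb Z$ are $O(\epsilon)$. For small $\epsilon$, this and (2.2) give the two inequalities.

The function $G$ is continuous at $l\alpha_j$ for $l\ne0$. So for small $\epsilon$,
$$i_j(k_j+l)=T+i_j(l)\qquad(0<|l|\le l_0),$$
since the two sides are integers differing by less than $1$. For $|l|>l_0$, both $|i_j(l)|$ and $|i_j(k_j+l)-T|$ exceed $d_0$, by (2.2). Finally, $k_j+l$ and $|l|$ have the same parity, so the corresponding iterates are either both good or both not good. This proves (5.1). ∎

**Lemma 5.2.** *If the sequence $d\mapsto M_d^j$ is eventually periodic, then $i(c_j^m)=m\Delta_j$ for every good iterate. In particular, $M_d^j\le1$ for all $d$.*

*Proof.* Write $c,\Delta,\alpha$ for the data of $c_j$. We may assume that $\mu\ge1$. Fix a good iterate $c^{m_0}$, and let $P$ be an eventual period.

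The mean value of $M_d^j$ is $1/\Delta$ or $1/(2\Delta)$, so $\Delta$ is rational. Choose an even $Q>0$ such that $Q\Delta\in P\mathbb Z$ and the closure $H$ of $\mathbb ZQ\alpha$ in $(\mathbb R/\mathbb Z)^\mu$ is connected. Put $Y=m_0\alpha+H$. The points $m\alpha$ with $m\equiv m_0\pmod Q$ and $m$ large are dense in $Y$, and the corresponding iterates are good.

Each coordinate $x_i$ is a nontrivial character of $H$, because $\alpha_i$ is irrational. Hence $G$ has mean zero on $Y$. Also, each set
$$Z_{i,l}=\{x\in Y:x_i+l\alpha_i=0\}$$
is a finite union of affine subtori of codimension one in $Y$. Since $2Q\sum\alpha_i=Q\Delta-Qh$ is an integer, $2\sum x_i$ is constant on $Y$. So $x\mapsto G(x+l\alpha)$ is locally constant on $Y\setminus\bigcup_iZ_{i,l}$.

We claim that no component of $Z_{i,0}$ is a component of $Z_{i',l}$ with $l\ne0$. Since $Qm_0\alpha\in H$ and $H$ is divisible, $Y$ contains a torsion point. So $Y$, and every component of $Z_{i,0}$, is a rational affine subtorus and contains a torsion point. But every point of $Z_{i',l}$ has an irrational coordinate. This proves the claim.

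Suppose $G$ is not constant on $Y\setminus\bigcup_iZ_{i,0}$. Then it takes different values on the two sides of some open piece of a wall $Z_{i,0}$. Choose $l_0$ with $l_0\Delta>2n$. By the claim, this piece contains a point $x$ lying on no $Z_{i',l}$ with $0<|l|\le l_0$.

Choose large $m',m''\equiv m_0\pmod Q$ such that $m'\alpha$ and $m''\alpha$ are close to $x$, on opposite sides of the wall. Put $T=(m''-m')\Delta\in P\mathbb Z$. Then
$$i(c^{m''+l})=i(c^{m'+l})+T\quad(0<|l|\le l_0),\qquad i(c^{m''})\ne i(c^{m'})+T.$$
Let $d=i(c^{m'})$. By (2.2), only the iterates $m'+l$ with $|l|\le l_0$ can have index $d$. Likewise, only the iterates $m''+l$ with $|l|\le l_0$ can have index $d+T$. Therefore $M_d^j=M^j_{d+T}+1$, contradicting periodicity.

So $G$ is constant off the walls $Z_{i,0}$. The constant is its mean, which is zero. The point $m_0\alpha$ lies on none of these walls, so $G(m_0\alpha)=0$. ∎

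## 6. Proofs of Theorem B and Corollary C

For each slope $\rho$, put $M_d^\rho=\sum_{\rho_j=\rho}M_d^j$. Let $C$ be the constant of Proposition 3.1, and put $C_2=n+C\max_j\rho_j$. This constant does not depend on $p$.

A finite positive endpoint $a$ of a bar of degree $d$ is the length of a good iterate of index $d-1$, $d$ or $d+1$. If that iterate has slope $\rho$, then (2.2) gives
$$|\rho a-d|\le n. \tag{6.1}$$
Consequently, a finite bar containing $t$ has degree within $C_2$ of $\rho t$ for some slope $\rho$.

### Step 1. The infinite bars have one slope

Fix a large prime $p$, and order the infinite bars by degree. By (2.3) and Proposition 3.1(b), consecutive bars have degrees, and initial points, a bounded distance apart. By (6.1), all but finitely many of them therefore begin at iterates of a single slope $\rho(p)$.

There are finitely many slopes. So we may fix an infinite set of large primes on which $\rho(p)$ has a constant value $\rho_*$. Put $\theta_\rho=1$ if $\rho=\rho_*$, and $\theta_\rho=0$ otherwise.

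### Step 2. Periodicity on long intervals

Take $p$ in this set, and $W=[t_0,t_1]$ from Proposition 4.2. Choose $t_0$ so large that the intervals $\rho W$, for distinct slopes, are more than $C_2$ apart. We also require that they lie above the degrees of the finitely many exceptional infinite bars.

Fix a slope $\rho$. Call $d$ *inner* if
$$\rho t_0+C_2<d<\rho t_1-C_2.$$
For inner $d$, the following hold.

* (i) A good iterate of index $d-1$, $d$ or $d+1$ has length in $W$ if and only if it has slope $\rho$. This follows from (2.2).
* (ii) A finite bar of degree $d$ with one endpoint in $W$ has both endpoints in $W$. Indeed, by (i) and (6.1), that endpoint is more than $C$ away from $t_0$ and $t_1$.
* (iii) Exactly $\theta_\rho(\varepsilon_d+\varepsilon_{d-1})$ infinite bars of degree $d$ begin in $W$. This follows from (i), (2.3) and Step 1.
* (iv) Neither $N_{t_0}$ nor $N_{t_1}$ has a generator of degree $d$. This follows from Proposition 4.2(1) and the sentence after (6.1).

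Let $B_d$ be the number of bars of degree $d$ ending in $W$. By (iv) and freeness, $\dim N^d_{t_0}$ and $\dim N^d_{t_1}$ do not depend on the inner principal degree $d$. So Proposition 4.2(2) and (i) give an integer $J_\rho$ with
$$B_d=M^\rho_{d+1}=J_\rho\qquad(d\text{ inner and principal}). \tag{6.2}$$

Now count the endpoints in $W$ that come from local homology of an inner degree $d$. By §2.3 and (i)–(iii),
$$M_d^\rho+M_{d-1}^\rho=\theta_\rho(\varepsilon_d+\varepsilon_{d-1})+B_d+B_{d-1}. \tag{6.3}$$
Let $d$ be principal, with $d-2$ and $d+2$ inner. Apply (6.3) in degrees $d$ and $d+1$. Using (6.2) and $\varepsilon_{d\pm1}=0$, we obtain
$$B_{d-1}=M_d^\rho-\theta_\rho\varepsilon_d=B_{d+1}.$$
Together with (6.2), this shows that $M_d^\rho-\theta_\rho\varepsilon_d$ is $2$-periodic on an interval of degrees of length $\rho p\ell_0-O(1)$. The error term is independent of $p$. Letting $p$ grow gives arbitrarily long such intervals, arbitrarily far out.

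### Step 3. Proof of (1.1)

Fix $d_0\ge n$. For $T$ as in Lemma 5.1 and $n\le d\le d_0$, we have
$$M^\rho_{T+d}=M_d^\rho,\qquad\varepsilon_{T+d}=\varepsilon_d.$$
These $T$ have bounded gaps. So for some $T$, the block $[T+n,T+d_0]$ lies in one of the intervals of Step 2. As $d_0$ is arbitrary, $M_d^\rho-\theta_\rho\varepsilon_d$ is $2$-periodic for all $d\ge n$.

Sum over $\rho$ and use (2.4). It follows that $M_d-b_d$ is $2$-periodic for $d\ge n$. By (2.6),
$$Q_{d+2}-Q_d=(M_{d+2}-b_{d+2})-(M_{d+1}-b_{d+1}).$$
The right side is constant on each parity class of $d\ge n$. Since $0\le Q_d\le M_d$ is bounded, these constants vanish. So $M_d-b_d$ equals a constant $J\ge0$ for all $d\ge n$.

### Step 4. Proof of (1.2)

Let $q_+$ be the number of $c_j$ having a good iterate of principal index. Let $q_-$ be the number having a good iterate of non-principal index. The two classes are disjoint by §2.3, so $q\ge q_++q_-$.

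By (1.1), the Morse type numbers of each class are eventually periodic. Those of the first class take values at least $2$, by (2.4). Those of the second class equal $J$ in every large non-principal degree. By Lemma 5.2, a class with only one member has Morse type numbers at most $1$. Hence
$$q_+\ge2,\qquad q_-\ge\min\{J,2\}. \tag{6.4}$$

Let
$$e=\sum_{j:\ c_j^2\text{ good}}(-1)^{i(c_j^2)-n+1},$$
so that $e\le q_+$. Choose a non-principal $d_0\ge n$ and a large $T$ from Lemma 5.1. Multiply (5.1) by $(-1)^{d-n+1}$, and sum over $j$ and over $|d|\le d_0$. Since $T$ and the $k_j$ are even,
$$\sum_{|d|\le d_0}(-1)^{d-n+1}M_{T+d}=2\sum_{d=0}^{d_0}(-1)^{d-n+1}M_d+e.$$
By (1.1), the left side is $\sum_{|d|\le d_0}b_{T+d}-J$. By (2.6), the right side is $2\sum_{d=0}^{d_0}b_d-2Q_{d_0}+e$. So (2.5) gives
$$q_+\ge e=r-J+2Q_{d_0}\ge r-J. \tag{6.5}$$
Inequalities (6.4) and (6.5) give (1.2). This proves Theorem B, and hence Theorem A. ∎

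### Proof of Corollary C

1. The hypothesis says that $q_-\le1$. So $J\le1$ by (6.4), and $q\ge r$ by (1.2).

2. Here $M_0=0$. Equation (5.1) with $d=0$ gives $M_T^j\le1$ for every $j$. Since $n$ is odd, $T$ is principal and $b_T=2$. So $q_+\ge M_T=J+2$. Adding this to (6.5) gives $q_+\ge(n+3)/2$. If $J\ge2$, then $q\ge q_++2\ge(n+7)/2$. If $J\le1$, then $q\ge n+1\ge(n+7)/2$.

3. Suppose at most one $c_j$ is non-hyperbolic. The sequence $M_d^j$ is eventually periodic for each hyperbolic $c_j$, and hence, by (1.1), for every $j$. Lemma 5.2 gives $i(c_j^m)=m\Delta_j$ for all good iterates. Thus $M_0=0$, and every good $c_j^{k_j}$ in Lemma 5.1 has index exactly $T$. Since $n$ is even, $T$ is non-principal. So (5.1) and (1.1) give $e=-M_T=-J$, which contradicts (6.5). ∎
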